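\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Root numbers in large families of elliptic curves and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every large family of elliptic curves over $\Q$ defined by
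congruence conditions, ordered by height, each root number occurs for a positive
proportion of the curves. This includes the semistable curves and the curves of
squarefree discriminant, where the usual method of quadratic twisting is
unavailable. The proof is unconditional. It passes the parity barrier of sieve
theory by constructing many quadruples of curves whose root numbers have product
$-1$. As an application, we find many curves with almost prime discriminant
whose $n$-Selmer groups are nontrivial for all $n\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

Every elliptic curve $E/\Q$ has a unique model $v^2=u^3+a_4u+a_6$ with
$a_4,a_6\in\Z$ which is \emph{reduced} at each prime $p$, meaning that
$p^4\nmid a_4$ or $p^6\nmid a_6$. Its height is $H(E)=\max(4|a_4|^3,27a_6^2)$, and
$\asymp X^{5/6}$ curves have height less than $X$. We write $\Disc(E)$ for the
minimal discriminant, $N_E$ for the conductor, and $w(E)=\pm1$ for the root
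number, the sign in the functional equation of $L(E,s)$.

For each $p$, let $\Sigma_p\subset\Z_p^2$ be a set of reduced pairs with nonempty
interior. Suppose that, for all large $p$, it contains every pair with
$p^2\nmid4a_4^3+27a_6^2$. We call the set of curves with $(a_4,a_6)\in\Sigma_p$
for all $p$ a \emph{large family}. This follows Bhargava and Shankar \cite{BS2},
except that we impose no condition at infinity. The semistable curves form a
large family, as do the curves of squarefree discriminant.

Root numbers are expected to be equidistributed in every large family
\cite[\S4.1]{BS3}. The obstacle is that, for curves of squarefree discriminant,
$w(E)$ is essentially the M\"obius function of $4a_4^3+27a_6^2$ times a Jacobi
symbol. Thus one meets the parity problem, for a polynomial which takes only
$O(X^{5/6})$ values on curves of height less than $X$. Earlier work includes the
following.

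\begin{itemize}
\item Wong \cite{Wong} and Bhargava and Shankar \cite{BS3,BS5} constructed
particular families of positive density in which the root number is
equidistributed. The family in \cite{BS5} has density above $55\%$. The method
pairs each curve with a quadratic twist. It says nothing about semistable
curves, since a nontrivial quadratic twist of a semistable curve is never
semistable.

\item Helfgott \cite{Hel} computed average root numbers in one-parameter
families, in general assuming Chowla's conjecture and the squarefree sieve
conjecture. In his work on nonvanishing for the two-parameter family, Young
\cite{You} assumed a hypothesis on root numbers in addition to GRH.

\item Ter\"av\"ainen \cite{Ter} proved that the Liouville function of
$ax^2+by^3$ takes each sign infinitely often, for $1\le a,b\le100$. Merikoski
\cite{Mer} obtained cancellation in $\mu(ax^2+by^3)$ under a conjecture on Hecke
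eigenvalues, and noted that the Jacobi symbol obstructs an extension to root
numbers. The unconditional bilinear estimates of Grimmelt, Merikoski, Pandey and
Pascadi \cite{GMPP} treat $x^2+h$ for almost all $h$ in an interval, which does
not cover $h=y^3$.
\end{itemize}

To our knowledge, it has not been ruled out that $100\%$ of semistable curves
have root number $+1$, or that $100\%$ have root number $-1$. We rule out both, in
every large family.

\begin{thm}\label{thm:main}
Let $\cF$ be a large family and let $\epsilon=\pm1$. Then, for large $X$,
\[
\#\{E\in\cF : H(E)<X,\ w(E)=\epsilon\}\gg_{\cF}X^{5/6}.
\]
The same bound holds with $w(E)\theta(N_E)$ in place of $w(E)$, uniformly over
all completely multiplicative functions $\theta$ with values in $\{\pm1\}$.
\end{thm}

\begin{cor}\label{cor:selmer}
In every large family, a positive proportion of the curves have $L(E,1)=0$, have
$p^\infty$-Selmer group of odd corank for every prime $p$, and satisfy
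$|\Sel_n(E)|\ge n$ for every $n$. In particular, the average analytic rank of
semistable elliptic curves is bounded away from zero.
\end{cor}

We do not prove equidistribution. The proportion we obtain is small and we do not
compute it. All the curves we construct have negative discriminant.

Here is the idea of the proof. Up to a constant, the discriminant is $x^2+y^3$.
An identity in six variables produces \emph{quartets} of curves with the same
$y$, for which the values of $x^2+y^3$ have the shape
\[
ABC,\qquad AB'C',\qquad A'BC',\qquad A'B'C.
\]
Their product is a square, so the four M\"obius factors cancel. We arrange that
the four Jacobi symbols have product $-1$, even though the curves are as close as
we please at finitely many given primes. Each quartet then contains both root
numbers. Multiplicative relations among values of a quadratic polynomial have
been used before to find infinitely many sign changes of the Liouville function;
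see \cite{BCG,Ter}.

The main work is to show that a set of curves meeting every quartet has positive
density. Heuristically, a typical value of $x^2+y^3$ has about
$(\log X)^{\log3}$ factorizations $ABC$, and each extends to about one quartet.
Asking that the other three values also have a typical number of prime factors
costs a factor $(\log X)^{2-\log3}$. This leaves $(\log X)^{2\log3-2}$ quartets,
and so the argument succeeds because $\log3>1$. The same inequality, with a
similar restriction to typical integers, underlies the theorem of Maier and
Tenenbaum \cite{MT} on close divisors. We make this rigorous by a weighted second
moment argument.

\medskip
{\bf Sieve application: Selmer groups and almost prime discriminants.}
Ishitsuka, Taniguchi, Thorne and Xiao \cite{ITTX} evaluated the Fourier transform
of the singular binary quartic forms. They deduced that there are
$\gg X^{5/6}/\log X$ nontrivial $2$-Selmer elements on curves of height less than
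$X$ whose discriminant is squarefree with at most four prime factors. They also
suggested analogues for $n=3,4,5$, where parametrizations of $\Sel_n$ by coregular
spaces are known. Controlling the root number treats every $n$ at once.

\begin{thm}\label{thm:ap}
There is an absolute constant $k_0$ with the following property. For
$\epsilon=\pm1$ and large $X$, there are $\gg X^{5/6}/(\log X)^4$ elliptic curves
$E/\Q$ with $H(E)<X$ and $w(E)=\epsilon$ such that $\Disc(E)$ is squarefree with at
most $k_0$ prime factors. Those with $\epsilon=-1$ satisfy $|\Sel_n(E)|\ge n$ for
every $n$.
\end{thm}

For $n=2$, the result of \cite{ITTX} has fewer prime factors and a better power
of the logarithm.

\medskip
{\bf Summary of the paper.}
In Section \ref{sec:quartets} we construct quartets and state the key analytic
result, Theorem \ref{thm:hit}. Section \ref{sec:box} gives a level of distribution
for integer points on $KUV=x^2+y^3$. We use it to count quartets in Section
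\ref{sec:first} and pairs of quartets in Section \ref{sec:second}. The proofs are
completed in Section \ref{sec:proofs}.

\section{Root numbers and quartets}\label{sec:quartets}

\subsection{Local conditions}
Let $E(x,y)$ be the curve with $a_4=y/12$ and $a_6=x/108$. Then
\[
x^2+y^3=432(4a_4^3+27a_6^2),\qquad \max(x^2,|y|^3)=432\max(4|a_4|^3,27a_6^2).
\]
Recall that $w(E)=-\prod_pw_p(E)$. Here $w_p=1$ for good or nonsplit
multiplicative reduction, and $w_p=-1$ for split multiplicative reduction. Away
from the discriminant locus, $w_p$ is a locally constant function of
$(a_4,a_6)\in\Z_p^2$ \cite{Roh,Hal,Hel}. So is the conductor exponent, by Tate's
algorithm.

Fix a large family $\cF$ and a large absolute constant $p_0$. Take a finite set of
primes containing all $p\le p_0$ and all the exceptional primes in the definition
of $\cF$. Choose an integer pair of nonzero discriminant lying in the interior of
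$\Sigma_p$ for each of them, and let $(x_0,y_0)$ be the corresponding value of
$(x,y)$. Let $M$ be a sufficiently high power of the product of these primes.
Then $108\mid M$, and for $(x,y)\equiv(x_0,y_0)\pmod M$ the following hold:
\begin{itemize}
\item for $p\mid M$, the coefficients of $E(x,y)$ lie in $\Sigma_p$, and $w_p$ and
the conductor exponent are independent of $(x,y)$;
\item $x^2+y^3=m_0n$ with $(n,M)=1$, where $m_0$ is a fixed positive divisor of
$M$ with $v_p(m_0)<v_p(M)$ for all $p\mid M$.
\end{itemize}

Suppose also that $n$ is positive and squarefree. Then $E(x,y)\in\cF$, and its
conductor is a fixed multiple of $n$. If $p\mid n$, then $p\nmid x$ and the
reduction is multiplicative. It is split exactly when $6a_6=2x/36$ is a square
modulo $p$. Hence, for a fixed sign $\epsilon_0$,
\begin{equation}\label{eq:root}
w(E(x,y))=\epsilon_0\,\mu(n)\leg{2x}{n}.
\end{equation}

\subsection{The identity}
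Let $r,s,t,A,B,C,x,y$ be integers satisfying
\begin{equation}\label{eq:def}
2x=tA+sB+rC-rst,\qquad x^2+y^3=ABC.
\end{equation}
Put
\begin{gather*}
A'=rs-A,\qquad B'=rt-B,\qquad C'=st-C,\\
x_1=x,\qquad x_2=x-tA,\qquad x_3=x-sB,\qquad x_4=rC-x.
\end{gather*}
Then $x_2^2+y^3=A\bigl(BC-t(2x-tA)\bigr)=A(rt-B)(st-C)$. By this and two
symmetric computations,
\begin{equation}\label{eq:four}
(x_i^2+y^3)_{1\le i\le4}=(ABC,\ AB'C',\ A'BC',\ A'B'C).
\end{equation}
Directly from \eqref{eq:def} we also have
\begin{equation}\label{eq:diff}
\begin{aligned}
x_1-x_2&=tA,&\quad x_1-x_3&=sB,&\quad x_1+x_4&=rC,\\
x_4-x_3&=tA',& x_4-x_2&=sB',& x_2+x_3&=-rC',
\end{aligned}
\end{equation}
and
\begin{equation}\label{eq:linear}
\begin{gathered}
rC'=tA+sB-2x,\\
C'A'=CA-2sx+s^2B,\qquad C'B'=t^2A-2tx+CB.
\end{gathered}
\end{equation}

\begin{prop}\label{prop:sign}
Suppose that $A,A',B,B',C,C'$ are positive, that $M$ divides $s$ and $t$, and
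that $(BC,M)=1$. Suppose that $(\varsigma x,y)\equiv(x_0,y_0)\pmod M$ for a sign
$\varsigma$, and that each $n_i=(x_i^2+y^3)/m_0$ is squarefree. Then the four
curves $E_i=E(\varsigma x_i,y)$ lie in $\cF$, the product of their conductors is a
square, and
\[
w(E_1)w(E_2)w(E_3)w(E_4)=-1.
\]
\end{prop}

\begin{proof}
By \eqref{eq:diff}, all the $x_i$ are congruent modulo $M$, so \eqref{eq:root}
applies to each $E_i$. The integers $B,B',C,C'$ are prime to $M$, and hence
$A/m_0$ and $A'/m_0$ are integers prime to $M$. By \eqref{eq:four}, each of these
six integers occurs as a factor in exactly two of the $n_i$. Thus $\prod n_i$ is a
square, $\prod\mu(n_i)=1$, and
\[
\prod_iw(E_i)=\leg{x_1x_2}{A/m_0}\leg{x_3x_4}{A'/m_0}\leg{x_1x_3}{B}
\leg{x_2x_4}{B'}\leg{x_1x_4}{C}\leg{x_2x_3}{C'}.
\]
By \eqref{eq:diff}, the first four symbols are $1$ and the last two have product
$\leg{-1}{CC'}$. Now $C$ and $C'$ are positive and odd, and $4\mid C+C'$. So
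$CC'\equiv3\pmod4$, and the product is $-1$.
\end{proof}

\subsection{Quartets}
Let $\delta=10^{-4}$, let $\eta>0$ be small, and let $T$ be large in terms of
$\eta$ and $M$. Put
\[
z=T^\eta,\qquad L=\log T,\qquad \cP=\{p\le z: p\nmid M\}.
\]
A \emph{quartet} is a solution $Q$ of \eqref{eq:def} in positive integers which
satisfies the following, where $\Pi(Q)=AA'BB'CC'$.
\begin{itemize}
\item[(Q1)] We have $T^\delta\le s,t\le T^{2\delta}$ and $3T\le rst\le5T$. Each of
$A/(rs)$, $B/(rt)$, $C/(st)$ lies in $[0.49,0.51]$.
\item[(Q2)] $M$ divides $s$ and $t$, $(BC,M)=1$, and
$(\varsigma x,y)\equiv(x_0,y_0)\pmod M$ for some sign $\varsigma$.
\item[(Q3)] $CC'$ is squarefree.
\item[(Q4)] $p^2\nmid\Pi(Q)$ for all $p\in\cP$.
\end{itemize}
Condition (Q1) gives $x/(rst)\in[0.235,0.265]$ and $y^3/(rst)^2\in[0.047,0.078]$.
Therefore
\begin{equation}\label{eq:sizes}
\frac xT,\quad \frac y{T^{2/3}},\quad \frac{tA}{2T},\quad \frac{sB}{2T}
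\quad\text{all lie in }[1/2,2].
\end{equation}

The \emph{vertices} of $Q$ are the four pairs $(|x_i|,y)$. Replacing two of
$A,B,C$ by their primed versions changes $x$ into $-x_2$, $-x_3$ or $x_4$. These
three involutions preserve (Q1)--(Q4) and $\Pi$, and they move each vertex into
the first position.

\begin{thm}\label{thm:hit}
For a suitable $\eta=\eta(M,x_0,y_0)>0$, the following hold for all large $T$ and
all $\cB\subset\Z^2$.
\begin{itemize}
\item[(i)] If $\cB$ contains a vertex of every quartet, then $|\cB|\gg T^{5/3}$.
\item[(ii)] If $\cB$ contains a vertex of every quartet for which $\Pi$ has no
prime factor in $\cP$, then $|\cB|\gg T^{5/3}L^{-4}$.
\end{itemize}
\end{thm}

In what follows, $\varepsilon>0$ is arbitrarily small. Implied constants may depend
on $M,x_0,y_0$ and $\varepsilon$. In Sections \ref{sec:box} and \ref{sec:first} they
do not depend on $\eta$. The constants in local estimates such as $O(1/p)$ are
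absolute. We take $p_0$ so large that the factors $1+O(1/p)$ which occur below lie
in $[0.99,1.01]$ for $p>p_0$.

\section{Box estimate for the hypersurface $KUV=x^2+y^3$}\label{sec:box}

For an integer $K\ge1$, let $\cX_K$ be the hypersurface $KUV=x^2+y^3$ in the
variables $(x,y,U,V)$. Where $U\ne0$, a point is determined by $(x,y,U)$. We give
$\cX_K(\Z_p)$ the measure
\[
\mu_p=|U|_p^{-1}\,dx\,dy\,dU.
\]
Let $\cR$ be the set of $(x,y)\in\Z^2$ with $x/T$ and $y/T^{2/3}$ in $[1/3,3]$.
Let $\rho(q)$ be the number of solutions of $x^2+y^3\equiv0\pmod q$.

\subsection{Local densities}

\begin{lem}\label{lem:roots}
We have $\rho(q)\ll q^{7/6+\varepsilon}$. For $q\le3T$, there are
$O(T^{5/3}q^{-5/6+\varepsilon})$ pairs $(x,y)\in\cR$ with $q\mid x^2+y^3$.
\end{lem}

\begin{proof}
For given $y$, the number of roots $x$ modulo $q$ is
$\ll q^\varepsilon(y^3,q)^{1/2}$, and
\[
(y^3,q)^{1/2}\le\min\bigl((y,q)^{3/2},q^{1/2}\bigr)\le(y,q)\,q^{1/6}.
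\]
Now use $\sum_{1\le y\le Y}(y,q)\ll Yq^\varepsilon$.
\end{proof}

Let $p\nmid6K$. We call an integral linear form in $(U,V,x)$ \emph{tangent} at
$[m:n]\in\mathbb P^1(\F_p)$ if, modulo $p$, it is a nonzero multiple of
\[
\ell=m^2KU-2mnx+n^2V.
\]
Forms tangent at distinct points are not proportional modulo $p$. We have
\begin{align*}
m^2(x^2-KUV)&=(mx-nV)^2-V\ell,\\
n^2(x^2-KUV)&=(nx-mKU)^2-KU\ell.
\end{align*}
So on the plane $\ell=0$ over $\F_p$, the form $x^2-KUV$ is the square of a linear
form. This linear form is nonzero, because $x^2-KUV$ is nondegenerate.

\begin{lem}\label{lem:local}
Let $p\ge5$ and $p^2\nmid K$.
\begin{itemize}
\item[(a)] Each residue class in $\cX_K(\F_p)$ with $(x,y)\ne(0,0)$ has measure
$|K|_p\,p^{-3}$. The other classes have total measure $O(p^{-2})$.
\item[(b)] The total measure is $1+O(p^{-2})$ if $p\nmid K$, and
$p^{-1}+O(p^{-2})$ if $p\mid K$.
\item[(c)] Let $p\nmid K$. Two linear forms in $(U,V,x)$ which are independent
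modulo $p$ are both divisible by $p$ on a set of measure $O(p^{-2})$.
\item[(d)] Let $p\nmid K$ and let $\ell$ be tangent. The set where $p\mid\ell$ has
measure $p^{-1}+O(p^{-2})$, and its subset where $p\mid y$ has measure $O(p^{-2})$.
On each residue class with $p\mid\ell$ and $p\nmid y$, the value $\ell/p$ is
uniformly distributed modulo $p$. In particular, $p^2\mid\ell$ on a set of measure
$O(p^{-2})$.
\end{itemize}
\end{lem}

\begin{proof}
On a class with $p\nmid y$ we may solve for $y$ by Hensel's lemma, and a change of
variables gives $\mu_p=|K|_p\,dU\,dV\,dx$. Similarly $\mu_p=|K|_p\,dU\,dV\,dy$ if
$p\nmid x$. Splitting according to $k=v_p(U)$, the set where $p$ divides $x$ and
$y$ has measure at most $3p^{-2}+\sum_{k\ge3}\rho(p^k)p^{-2k}\ll p^{-2}$. This
proves (a), and the uniform distribution in (d).

The rest follows by counting points over $\F_p$. The map $v\mapsto(v^3,-v^2)$ is a
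bijection from $\F_p$ to the solutions of $x^2+y^3=0$. It follows that
$|\cX_K(\F_p)|=p^3$. Of these points, $2p-1$ have $x=y=0$ if $p\nmid K$, and $p^2$
do if $p\mid K$. This gives (b). In (c) there are at most $3p$ points. In (d), the
equation on the plane $\ell=0$ becomes $\xi^2+y^3=0$, where $\xi$ is one of two
coordinates on the plane. There are thus $p^2$ points, and $p$ of them have $y=0$.
\end{proof}

\subsection{Level of distribution}
Fix a nonzero smooth function $\phi\ge0$ supported in $[1/3,3]$. For
$T^{1/2}\le Y\le T$ put
\[
\Phi(x,y,U)=\phi(x/T)\,\phi(y/T^{2/3})\,\phi(U/Y),\qquad
c_\phi=\Bigl(\int\phi\Bigr)^2\int\phi(v)\frac{dv}v.
\]
The next estimate uses Poisson summation and Weil's bound, as in the treatment of
linear sums in \cite{Mer}.

\begin{prop}\label{prop:box}
Let $K,q\le T$, and suppose that every prime factor of $K$ divides $q$. For any
residue class $\Omega\subset\Z^4$ modulo $q$,
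\[
\sum_{\cX_K(\Z)\cap\Omega}\Phi=c_\phi T^{5/3}\prod_p\mu_p(\Omega_p)
+O(K^2T^{5/3-1/25}),
\]
where $\Omega_p$ is the intersection of $\cX_K(\Z_p)$ with the closure of
$\Omega$.
\end{prop}

\begin{proof}
Write $U=U_1U_2$, where $U_1$ is the product of the primes $p\nmid q$ with
$v_p(U)=1$. Then $U_2$ is a divisor of $q$ times a squarefull number, so it takes
$O(T^\varepsilon Z^{1/2})$ values up to any $Z$. Take $Z=T^{1/8}$. By Lemma
\ref{lem:roots} and the divisor bound, the terms with $U_2>Z$ contribute
\begin{equation}\label{eq:tail}
\ll T^{5/3+\varepsilon}\sum_{U_2>Z}U_2^{-5/6+\varepsilon}\ll T^{5/3-1/25}.
\end{equation}

Fix $U$ with $U_2\le Z$, and put $q'=qKU_2$, which is prime to $U_1$. Let $V_0$ be
the class of $V$ prescribed by $\Omega$. The condition on $V$ is that
$x^2+y^3\equiv KUV_0\pmod{qKU}$. So our conditions say that $U_1\mid x^2+y^3$ and
that $(x,y)$ lies in a certain set of classes modulo $q'$. This set depends only on
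$U_2$ and on $u=U_1\bmod q$; it is empty if $U$ is not in the prescribed class. It
has at most $(KU_2)^2$ elements, and its density $\nu(U_2,u)$ is at most
$\min(q^{-2},\rho(U_2)U_2^{-2})$.

Put $H_1=q'U_1/T$ and $H_2=q'U_1/T^{2/3}$. By Poisson summation, the sum of
$\phi(x/T)\phi(y/T^{2/3})$ over one class, subject to $U_1\mid x^2+y^3$, equals
\[
\frac1{H_1H_2}\sum_{h,k\in\Z}\widehat\phi\Bigl(\frac h{H_1}\Bigr)
\widehat\phi\Bigl(\frac k{H_2}\Bigr)\,\zeta_{h,k}
\sum_{v\bmod U_1}e^{2\pi i\,\overline{q'}(hv^3-kv^2)/U_1},
\]
where $|\zeta_{h,k}|=1$ and $\zeta_{0,0}=1$. As $U_1$ is squarefree, Weil's bound
shows that the inner sum is $\ll U_1^{1/2+\varepsilon}(h,k,U_1)^{1/2}$. We sort by
$(h,k,U_1)$ and use $\sum_{n\ne0}|\widehat\phi(n/H)|\ll H$, valid for all $H>0$.
The terms $(h,k)\ne(0,0)$ then contribute
\[
\ll T^\varepsilon U_1^{1/2}(1+H_1^{-1}+H_2^{-1})
\ll T^\varepsilon\bigl(U_1^{1/2}+TU_2^{-1}U_1^{-1/2}\bigr).
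\]
Summing over the classes, over $U_1\le3T/U_2$, and over $U_2$, we obtain
\[
\ll K^2T^{3/2+\varepsilon}\sum_{U_2\le Z}U_2^{1/2}\ll K^2T^{5/3-1/25}.
\]

The terms $h=k=0$ give $(\int\phi)^2T^{5/3}\nu(U_2,u)\phi(U/Y)/U_1$. By M\"obius
inversion, the sum of $\phi(U_1U_2/Y)/U_1$ over squarefree $U_1\equiv u\pmod q$
prime to $U_2$ is
\[
\frac1q\prod_{p\mid U_2,\ p\nmid q}(1-p^{-1})\prod_{p\nmid qU_2}(1-p^{-2})
\int\phi(v)\frac{dv}v+O\bigl(T^\varepsilon(U_2/Y)^{1/2}\bigr).
\]
The errors here total $O(T^{5/3+\varepsilon}ZY^{-1/2})$, which is acceptable.

Summed over $u\in(\Z/q\Z)^\times$, the main term is $c_\phi T^{5/3}$ times the
measure of the subset of $\prod_p\Omega_p$ where $v_p(U)=v_p(U_2)$ for
$p\mid qU_2$ and $v_p(U)\le1$ for all other $p$. Indeed, for these other $p$ the
local measure is $(1-p^{-1})(1+p^{-1})$. As $U_2$ varies, these subsets partition
$\prod_p\Omega_p$ up to a null set, since $\sum_p\mu_p(p^2\mid U)$ converges. Each
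has measure at most $\rho(U_2)U_2^{-2}$. We may therefore restore the terms
$U_2>Z$ at the cost \eqref{eq:tail}.
\end{proof}

\subsection{Sieving}
We use the fundamental lemma of the sieve with weights in $[0,1]$.

\begin{lem}\label{lem:sieve}
There is an absolute constant $u_0\ge1$ with the following property. Let
$\cP'\subset\cP$, and let $\psi_p$, for $p\in\cP'$, be functions from a finite
measure space to $[0,1]$. Suppose that for all squarefree $f$ composed of primes in
$\cP'$,
\[
\int\prod_{p\mid f}(1-\psi_p)=\mathcal V\prod_{p\mid f}\pi_p+R_f,
\qquad\mathcal V\ge0,\quad0\le\pi_p\le10/p.
\]
Then, with $\mathcal M=\mathcal V\prod_{p\in\cP'}(1-\pi_p)$,
\[
\Bigl|\int\prod_{p\in\cP'}\psi_p-\mathcal M\Bigr|
\le\frac12\mathcal M+\sum_{f\le z^{u_0}}|R_f|.
\]
\end{lem}

\begin{proof}
Take the weights $\lambda^\pm_f$ of \cite[Fundamental Lemma 6.3]{IK}, of level
$z^{u_0}$. They satisfy $|\lambda_f^\pm|\le1$. For large $u_0$, the sums
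$\sum_f\lambda_f^\pm\prod_{p\mid f}\pi_p$ equal $\prod_p(1-\pi_p)$ up to a relative
error of at most $1/2$. The inequalities
\[
\sum_f\lambda_f^-\prod_{p\mid f}(1-\psi_p)\le\prod_p\psi_p
\le\sum_f\lambda_f^+\prod_{p\mid f}(1-\psi_p)
\]
hold when all $\psi_p\in\{0,1\}$. They are affine in each $\psi_p$, so they hold
for $\psi_p\in[0,1]$. Now integrate.
\end{proof}

From now on we assume that $\eta\le\delta/(10u_0)$, so that
$z^{u_0}\le T^{\delta/10}$.

\begin{cor}\label{cor:box}
Let $K,q\le T^{20\delta}$, and suppose that every prime factor of $MK$ divides $q$.
Let $\psi$ be a function of $(x,y,U,V)$ modulo $q$. For each $p\in\cP$ not dividing
$q$, let $\psi_p$ be a function of $(x,y,U,V)$ modulo $p^2$ with
$\int(1-\psi_p)\,d\mu_p\le8/p$. Suppose that all these functions take values in
$[0,1]$. Then
\[
\sum_{\cX_K(\Z)}\Phi\,\psi\prod_p\psi_p=\mathcal M+O(T^{5/3-1/50}),
\]
where
\[
\mathcal M\asymp T^{5/3}\Bigl(\int\psi\prod_{p\mid q}d\mu_p\Bigr)
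\prod_{p\in\cP,\ p\nmid q}\int\psi_p\,d\mu_p.
\]
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:sieve}, using Proposition \ref{prop:box} on each class modulo
$qf^2$. By Lemma \ref{lem:local}(b), the total measures at primes $p\nmid q$ affect
only the implied constants. The remainders total
$O(q^4K^2z^{9u_0}T^{5/3-1/25})$, and $q^4K^2z^{9u_0}\le T^{121\delta}<T^{1/50}$.
\end{proof}

\section{Counting quartets}\label{sec:first}

\begin{prop}\label{prop:first}
Let $\kappa_p\in[0,0.95]$ for $p\in\cP$, and put
$D=\prod_{p\in\cP}\bigl(1-(1-\kappa_p)/p\bigr)$. Then
\[
\sum_Q\ \prod_{p\in\cP,\ p\mid\Pi(Q)}\kappa_p\asymp T^{5/3}L^2D^6,
\]
with constants independent of $\eta$ and of the $\kappa_p$.
\end{prop}

\begin{proof}
Fix $s,t,C$ satisfying those parts of (Q1)--(Q3) which involve only these
variables. Since $CC'$ is squarefree and $C+C'=st$, the integers $C,C',st$ are
pairwise coprime. In particular $(CC',M)=1$. By \eqref{eq:linear}, the solutions of
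\eqref{eq:def} correspond to the points $(x,y,A,B)\in\cX_C(\Z)$ for which $C'$
divides
\[
\ell=tA+sB-2x,
\]
and then $r=\ell/C'$.

We apply Corollary \ref{cor:box} with $K=C$, $q=M(CC')^2$ and $Y=2T/t$. For the
upper bound, take $\phi\ge1$ on $[1/2,2]$ and use \eqref{eq:sizes}. For the lower
bound, take $\phi\le1$ supported in a small fixed neighbourhood of $1$, and
restrict $2C/(st)$ to that neighbourhood. Then $sB/(2T)$, $\ell/(2T)$ and
$rst/(4T)$ are also close to $1$, so (Q1) holds. We now compute the local factors
by Lemma \ref{lem:local}.

\begin{itemize}
\item \emph{Primes $p\mid M$.} Given the congruence in (Q2), $B$ is a unit exactly
when $v_p(A)=v_p(m_0)$. These primes together give a positive constant.

\item \emph{Primes $p\mid C'$.} Since $C\equiv st$, the form $\ell$ is tangent at
$[1:s]$. So $p\mid\ell$ on a set of measure $p^{-1}+O(p^{-2})$. If $p\in\cP$, then
(Q4) also requires $p\nmid AA'BB'$. The part of this set where $p\mid ABy$ has
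measure $O(p^{-2})$. On each remaining class $r$ is uniformly distributed modulo
$p$, and $A'B'=(rs-A)(rt-B)$ vanishes for at most two values of $r$. So the measure
is still $p^{-1}+O(p^{-2})$.

\item \emph{Primes $p\mid C$.} There are $(p-1)p^2$ classes with $(x,y)\ne(0,0)$,
each of measure $p^{-4}$. By \eqref{eq:linear}, $p\mid AA'BB'$ exactly when
$p\mid AB(sB-2x)(tA-2x)$, which holds on $O(p^2)$ of them. The measure is
$p^{-1}+O(p^{-2})$, whether or not we impose (Q4).

\item \emph{Other primes $p\in\cP$.} Take $\psi_p=1$, $\kappa_p$ or $0$ according
as $v_p(AA'BB')$ is $0$, $1$ or larger. By \eqref{eq:linear}, the forms
$A,B,C'A',C'B'$ are tangent at $[1:0]$, $[0:1]$, $[1:s]$, $[t:C]$. So
$\int(1-\psi_p)\,d\mu_p\le8/p$. If $p\nmid st$, the four points are distinct, and
\[
\int\psi_p\,d\mu_p=1-4(1-\kappa_p)/p+O(p^{-2}).
\]
\end{itemize}
Up to an error $O(T^{5/3-1/50})$, the contribution of $(s,t,C)$ is therefore
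\begin{equation}\label{eq:stC}
\asymp\frac{T^{5/3}D^4}{(st)^2}\prod_{p\in\cP,\ p\mid CC'}\kappa_p
\prod_{p\in\cP,\ p\mid stCC'}\bigl(1+O(1/p)\bigr).
\end{equation}
Here we used that the factors $1+O(1/p)$ with $p>z$ have product $1+o(1)$. There
are at most $T^{8\delta}$ triples $(s,t,C)$, so the errors are negligible.

Next we sum over the integers $C$ prime to $M$ in an interval of length
$\asymp st$. We absorb the factors $1+O(1/p)$ at $p\mid CC'$ by replacing
$\kappa_p$ with $\kappa_p^\pm=\kappa_p(1\pm c_0/p)\le1$, for an absolute constant
$c_0$. We apply Lemma \ref{lem:sieve} as follows. If $p\mid st$, then $\psi_p$ is
the indicator of $p\nmid C$. Otherwise $\psi_p=1$, $\kappa_p^\pm$ or $0$ according
as $v_p(CC')$ is $0$, $1$ or larger, so that $\pi_p=2(1-\kappa_p)/p+O(p^{-2})$.

The remainders are $R_f\ll f^2$, and total $O(T^{3\delta/10})$. There are
$O(stL/z+\sqrt{st})$ values of $C$ with $p^2\mid CC'$ for some $p>z$. Both errors
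are negligible, since $st\ge T^{2\delta}$ and $D\gg1/L$. So the sum of
\eqref{eq:stC} over $C$ is
\[
\asymp\frac{T^{5/3}D^6}{st}\prod_{p\in\cP,\ p\mid st}\bigl(1+O(1/p)\bigr).
\]
For fixed $c_0$, the multiplicative functions
$\prod_{p\mid n,\ p\nmid M}(1\pm c_0/p)$ have finite positive mean values. Summing
over multiples $s,t$ of $M$ in $[T^\delta,T^{2\delta}]$ gives the result.
\end{proof}

\section{Counting pairs of quartets}\label{sec:second}

In this section implied constants may depend on $\eta$. Let $\kappa\in\{0,1/3\}$,
and let $\omega(n)$ be the number of primes \emph{in $\cP$} dividing $n$. Put
\[
\wt(Q)=\kappa^{\omega(\Pi(Q))},\qquad\text{with }0^0=1.
\]
Call $Q$ \emph{regular} if the product of the primes in $\cP$ dividing $\Pi(Q)$ is
at most $T^{\delta/10}$.

Given $Q$, let $d$ be the product of the primes in $\cP$ dividing $x^2+y^3$. By
(Q2) and (Q4), we may write uniquely
\[
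A=m_0aU,\qquad B=bV,\qquad C=cW,\qquad abc=d,
\]
where $UVW$ has no prime factor $p\le z$. The \emph{core} of $Q$ is $(x,y,U,V,W)$.
A quartet is determined by its core together with $a,b,c,s,t$.

\begin{prop}\label{prop:second}
Summing over pairs of distinct regular quartets with the same core, we have
\[
\sum\wt(Q)\wt(\tilde Q)\ll T^{5/3}L^{9\kappa^2+6\kappa-7}.
\]
\end{prop}

\subsection{Parameters}
We mark the quantities attached to $\tilde Q$ with a tilde. The two quartets have
the same $d\le T^{\delta/10}$. Put
\[
K=m_0dW,\quad\sigma=bs,\quad\tau=m_0at,\quad
\tilde\sigma=\tilde b\tilde s,\quad\tilde\tau=m_0\tilde a\tilde t.
\]
Then $(x,y,U,V)\in\cX_K(\Z)$ and $\sigma\tau-K=m_0abC'$. The relations
\eqref{eq:linear} become
\begin{equation}\label{eq:linear2}
\begin{gathered}
rC'=\tau U+\sigma V-2x,\\
bC'A'=KU-2\sigma x+\sigma^2V,\qquad m_0aC'B'=\tau^2U-2\tau x+KV,
\end{gathered}
\end{equation}
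and similarly for $\tilde Q$. By (Q2)--(Q4), the integers $dW$, $C'$ and
$\tilde C'$ are squarefree, and $(C'\tilde C',MK)=1$.

\begin{lem}\label{lem:distinct}
If $Q\ne\tilde Q$, then $(\sigma,\tau)\ne(\tilde\sigma,\tilde\tau)$.
\end{lem}

\begin{proof}
By (Q3) we have $(c,st)=1$. A prime dividing $a$ and $s$ would divide both $A$ and
$A'=rs-A$, contrary to (Q4). So $(s,ac)=1$, and hence $b=(\sigma,d)$. Similarly
$a=(\tau,d)$. Thus $\sigma$, $\tau$ and the core determine $Q$.
\end{proof}

Fix $d$ and the two factorizations $d=abc=\tilde a\tilde b\tilde c$. Call
$\bv=(s,t,\tilde s,\tilde t,W)$ \emph{admissible} if it arises from a pair counted
in Proposition \ref{prop:second}. By (Q1) and \eqref{eq:sizes},
\[
\tau\asymp\tilde\tau,\qquad\sigma\asymp\tilde\sigma,\qquad
cW\asymp C'\asymp st,\qquad\tilde C'\asymp\tilde s\tilde t.
\]
So the admissible vectors lie in $O(L^2)$ dyadic boxes $\fB$. All sides of these
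boxes are $\gg T^\delta$, and the number of integer points in $\fB$ satisfies
\begin{equation}\label{eq:vol}
|\fB|\asymp WC'\tilde C'\qquad\text{for admissible }\bv\in\fB.
\end{equation}

Regard $C'=st-cW$ and $\tilde C'=\tilde s\tilde t-\tilde cW$ as polynomials in
$\bv$, and define
\begin{gather*}
R=\sigma\tilde\sigma\tau\tilde\tau(\sigma-\tilde\sigma)(\tau-\tilde\tau)
(\sigma\tilde\tau-K)(\tilde\sigma\tau-K),\\
g=(C',\tilde C'),\qquad h=(g,\ \sigma-\tilde\sigma,\ \tau-\tilde\tau).
\end{gather*}
For $p\nmid Md$ and a large absolute constant $c_1$, put
\[
j_p=c_1\bigl(p^{-1}\mathbf1_{p\le z,\ p\mid C'\tilde C'R}+\mathbf1_{p\mid g}
+p\,\mathbf1_{p\mid h}\bigr),\qquad J(\bv)=\prod_{p\nmid Md}(1+j_p).
\]
For $p\in\cP$ with $p\nmid d$, let $\Psi_p=0$ if $p\mid W$. Otherwise let
$\Psi_p=\kappa^i$, where $i$ counts how many of $C',\tilde C'$ are divisible by
$p$. Put $\Psi(\bv)=\prod_p\Psi_p$. Finally, $\Lambda(d)$ denotes a quantity of the
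form $\prod_{p\mid d}(1+O(1/p))$, not necessarily the same at each occurrence.

\subsection{The sum over the large variables}

\begin{lem}\label{lem:large}
The pairs with a given admissible $\bv$ have total weight
\[
\ll T^{5/3}L^{4\kappa-6}\,\frac{\kappa^{2\omega(d)}\Lambda(d)}{d}\cdot
\frac{\Psi(\bv)J(\bv)}{WC'\tilde C'}+T^{5/3-1/50}.
\]
\end{lem}

\begin{proof}
Apply Corollary \ref{cor:box} with $q=MKC'\tilde C'$, $Y=2T/\tau$, and $\phi\ge1$
on $[1/2,2]$. Let $\psi$ be the indicator of the conditions
\[
C'\mid\tau U+\sigma V-2x,\qquad\tilde C'\mid\tilde\tau U+\tilde\sigma V-2x.
\]
For $p\in\cP$ with $p\nmid q$, let $\psi_p=0$ if $p\mid UV$. Otherwise let
$\psi_p=\kappa^i$, where $i$ counts how many of $A'B'$, $\tilde A'\tilde B'$ are
divisible by $p$, as read off from \eqref{eq:linear2}. A pair is determined by its
point of $\cX_K(\Z)$, and its weight is at most
$\kappa^{2\omega(d)}\Psi(\bv)\,\psi\prod_p\psi_p$.

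We again use Lemma \ref{lem:local}. The primes dividing $M$ contribute $O(1)$, as
the total measure is always at most $\sum_{k\ge0}\rho(p^k)p^{-2k}$. Each $p\mid dW$
contributes $p^{-1}+O(p^{-2})$. So does each prime dividing exactly one of
$C',\tilde C'$, because the corresponding linear form is tangent. If $p\mid g$, the
two linear forms are independent modulo $p$ unless $p\mid h$. Such a prime
contributes $O(p^{-2})$ if $p\nmid h$, and $O(p^{-1})$ if $p\mid h$.

For the remaining $p\in\cP$, the forms which detect the divisibility of
$U,V,A',B',\tilde A',\tilde B'$ are tangent at
\[
[1:0],\quad[0:1],\quad[1:\sigma],\quad[\tau:K],\quad
[1:\tilde\sigma],\quad[\tilde\tau:K].
\]
So $\int(1-\psi_p)\,d\mu_p\le8/p$. If $p\nmid R$, the six points are distinct, and
\[
\int\psi_p\,d\mu_p=1-\frac{2+4(1-\kappa)}p+O(p^{-2}).
\]
By Mertens' theorem, the product over the remaining primes is
\[
\ll L^{4\kappa-6}\prod_{p\in\cP,\ p\mid dC'\tilde C'R}\bigl(1+O(1/p)\bigr).
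\]
Multiplying the local factors gives the lemma.
\end{proof}

\subsection{The sum over the small variables}

\begin{lem}\label{lem:small}
For each box $\fB$, we have
\[
\sum_{\bv\in\fB\text{ admissible}}\Psi(\bv)J(\bv)\ll|\fB|\,L^{2\kappa-3}\Lambda(d).
\]
\end{lem}

\begin{proof}
For admissible $\bv$ we have $J\ll T^\varepsilon h$. We first show that three sets of
admissible vectors contribute $O(|\fB|T^\varepsilon z^{-1/2})$, which is negligible.

\emph{Vectors with $h>z^{1/2}$.} By Lemma \ref{lem:distinct}, either
$\tau\ne\tilde\tau$ or $\sigma\ne\tilde\sigma$. We treat the first case, as the
second is symmetric. Choose $s,t,\tilde t$. Since $h\mid\tau-\tilde\tau$, there are
$O(T^\varepsilon)$ choices for $h$, and $h\ll T^{\delta/10}t\ll st/c\asymp W$. As
$(h,Md)=1$, both $\tilde s$ and $W$ are now determined modulo $h$. They are thus
confined to a proportion $O((h^{-1}+T^{-\delta})h^{-1})$ of their range.
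Multiplying by $T^\varepsilon h$ gives the claimed bound.

\emph{Vectors with $h\le z^{1/2}$ and $g>z$.} Choose $s,t,W$. There are
$O(T^\varepsilon)$ choices for $g\mid C'$. Since $\tilde C'\asymp\tilde s\tilde t$ is a
positive multiple of $g$, the number of choices for it is $O(1/z)$ times the number
of pairs $(\tilde s,\tilde t)$ in the box. It determines the product
$\tilde s\tilde t$, leaving $O(T^\varepsilon)$ pairs. So there are
$O(|\fB|T^\varepsilon/z)$ vectors, and each has $J\ll T^\varepsilon z^{1/2}$.

\emph{Vectors with $h\le z^{1/2}$ and $R=0$.} There are $O(|\fB|T^{-\delta})$ of
these, since $R$ is a nonzero polynomial of degree $10$. Each has
$J\ll T^\varepsilon z^{1/2}$.

For the other vectors, expand $J=\sum_ej_e$ over squarefree $e$ prime to $Md$,
where $j_e=\prod_{p\mid e}j_p$. If $j_e\ne0$, then $e$ divides the nonzero integer
$C'\tilde C'R$, and $j_e\ll T^\varepsilon gh/e\le T^\varepsilon z^{3/2}/e$. So the terms
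with $e>z^2$ also contribute $O(|\fB|T^\varepsilon z^{-1/2})$.

For $e\le z^2$, we extend the sum to all $\bv\in\fB$ by positivity. Let $p\nmid Md$.
In $\F_p^5$, the conditions $p\mid C'\tilde C'R$, $p\mid g$ and $p\mid h$ have
densities $O(p^{-1})$, $O(p^{-2})$ and $O(p^{-3})$ respectively. Indeed, the first
is the vanishing of a nonzero polynomial of bounded degree. The second determines
$W$ and forces $\tilde cst=c\tilde s\tilde t$. The third determines
$\tilde s,\tilde t,W$ from $s,t$. Hence $j_p$ has mean $O(p^{-2})$. In the same
way, $\Psi_p$ has mean $1-(3-2\kappa)/p+O(p^{-2})$.

The function $j_e$ is constant on each class modulo $e$. On such a class, apply
Lemma \ref{lem:sieve} to the $\Psi_p$ with $p\nmid de$. The remainders satisfy
$R_f\ll|\fB|e^{-5}\cdot efT^{-\delta}$, and total $O(|\fB|e^{-5}T^{-\delta/2})$.
Summing over the classes gives
\[
\sum_{\bv\in\fB}\Psi j_e\ll|\fB|\,L^{2\kappa-3}\Lambda(d)\prod_{p\mid e}O(p^{-2}),
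\]
and the sum over $e$ converges.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:second}]
There are $O(T^{13\delta})$ choices of $d$, its two factorizations, and $\bv$. So
the error terms in Lemma \ref{lem:large} are negligible. For each $d$ there are
$9^{\omega(d)}$ pairs of factorizations, and for each pair there are $O(L^2)$
boxes. By \eqref{eq:vol} and Lemmas \ref{lem:large} and \ref{lem:small}, the sum is
\[
\ll T^{5/3}L^{4\kappa-6}\cdot L^2\cdot L^{2\kappa-3}
\sum_d\frac{(9\kappa^2)^{\omega(d)}\Lambda(d)}d.
\]
The last sum is at most
$\prod_{p\le z}(1+9\kappa^2/p+O(p^{-2}))\ll L^{9\kappa^2}$.
\end{proof}

\section{Positive density and almost prime discriminants}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:hit}]
We first choose $\eta$. Take $\kappa=1/3$, and apply Proposition \ref{prop:first}
once with $\kappa_p=1/3$ and once with $\kappa_p=p^{1/\log z}/3<0.95$. The two sums
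have the same order of magnitude, uniformly in $\eta$, because
$\sum_{p\le z}(p^{1/\log z}-1)/p\ll1$. If $Q$ is not regular, its term in the second
sum is at least $\exp(\delta/(10\eta))\wt(Q)$. We may therefore fix $\eta$ so small
that the regular quartets carry at least half of the total weight. From now on,
constants may depend on $\eta$. The total weight is $\asymp T^{5/3}L^{-2}$.

Next we discard the quartets with too few prime factors. By Proposition
\ref{prop:first} with $\kappa_p=3^{-11/10}$,
\[
\sum_{\wt(Q)>L^{-2}}\wt(Q)\le L^{1/5}\sum_Q\wt(Q)^{11/10}
\ll T^{5/3}L^{-2+2(3^{-1/10}-9/10)}.
\]
This is $o(T^{5/3}L^{-2})$, since $(9/10)^{10}>1/3$.

For (i), take $\kappa=1/3$, and let $\mathcal Q$ be the set of regular quartets with
$\wt(Q)\le L^{-2}$. For (ii), take $\kappa=0$, and let $\mathcal Q$ be the set of
quartets with $\wt(Q)=1$; these are all regular. In both cases $\mathcal Q$ is
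stable under the three involutions, and
\begin{equation}\label{eq:mass}
\sum_{Q\in\mathcal Q}\wt(Q)\asymp T^{5/3}L^{6\kappa-4},\qquad
\max_{Q\in\mathcal Q}\wt(Q)\le L^{-6\kappa}.
\end{equation}

For a core $\gamma$, let $F(\gamma)$ be the total weight of the quartets in
$\mathcal Q$ with that core. We bound the diagonal terms by \eqref{eq:mass} and the
others by Proposition \ref{prop:second}, to obtain
\[
\sum_\gamma F(\gamma)^2\ll T^{5/3}\bigl(L^{-4}+L^{9\kappa^2+6\kappa-7}\bigr)
\ll T^{5/3}L^{-4}.
\]

Every quartet in $\mathcal Q$ has a vertex in $\cB$. By the involutions, those whose
\emph{first} vertex lies in $\cB$ carry at least a quarter of the weight. Each
$(x,y)$ belongs to $O(1)$ cores, since $UVW=(x^2+y^3)/(m_0d)$ has at most $3/\eta$
prime factors. The Cauchy--Schwarz inequality now gives
\[
T^{5/3}L^{6\kappa-4}\ll\sum_{\gamma:\ (x,y)\in\cB}F(\gamma)
\ll|\cB|^{1/2}\bigl(T^{5/3}L^{-4}\bigr)^{1/2}.
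\]
Thus $|\cB|\gg T^{5/3}L^{12\kappa-4}$, which proves both statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $T=X^{1/2}$. Let $\mathcal E$ be the set of $(x,y)\in\cR$ such that
$p^2\mid x^2+y^3$ for some prime $z<p\le3T^{1-\delta}$. If $p\nmid y$, then $x$ lies
in at most two classes modulo $p^2$. If $p\mid y$, then $p\mid x$. Hence
\begin{equation}\label{eq:exc}
|\mathcal E|\ll\sum_{z<p\le3T^{1-\delta}}\bigl(T^{5/3}p^{-2}+T^{2/3}\bigr)
\ll T^{5/3-\eta}.
\end{equation}
Let $\cB_0$ be the set of $(x,y)\in\cR$ such that, for some sign $\varsigma$, the
equation $E=E(\varsigma x,y)$ is the reduced model of a curve in $\cF$ with
$w(E)\theta(N_E)=\epsilon$.

Consider a quartet with no vertex in $\mathcal E$. By (Q1), every prime factor of
$\Pi$ is at most $3T^{1-\delta}$. Together with (Q2) and (Q4), this shows that the
four integers $n_i$ are squarefree. Proposition \ref{prop:sign} gives
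$\prod_iw(E_i)\theta(N_{E_i})=-1$. Four signs with product $-1$ include both $+1$
and $-1$, so some vertex lies in $\cB_0$.

Theorem \ref{thm:hit}(i), applied to $\cB_0\cup\mathcal E$, and \eqref{eq:exc} give
$|\cB_0|\gg T^{5/3}=X^{5/6}$. The constant does not depend on $\theta$. Distinct
points of $\cB_0$ give distinct reduced models, and these have height less than
$X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:selmer}]
If $w(E)=-1$, then $L(E,1)=0$ by the functional equation. Dokchitser and Dokchitser
\cite{DD} proved that, for every $E/\Q$ and every prime $p$, the corank of
$\Sel_{p^\infty}(E)$ is odd exactly when $w(E)=-1$. In that case
$\Sel_{p^\infty}(E)$ contains $\Q_p/\Z_p$. Since $\Sel_{p^k}(E)$ surjects onto
$\Sel_{p^\infty}(E)[p^k]$, we get $|\Sel_n(E)|\ge n$ for all $n$. Now apply Theorem
\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ap}]
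Let $\cF$ be the family of all elliptic curves. Choose $(x_0,y_0)$ so that
$E(x_0,y_0)$ has good reduction at every $p\mid M$. This is possible by
approximating $v^2=u^3+16$ at $2$ and $v^2=u^3+u$ at the odd primes. Now
$M,x_0,y_0$ and $\eta$ are absolute constants, and in Proposition \ref{prop:sign} we
have $\Disc(E_i)=-n_i$.

If $\Pi$ has no prime factor in $\cP$, then all prime factors of $n_i$ exceed $z$.
So $n_i$ has at most $k_0=\lfloor3/\eta\rfloor$ of them. Repeat the proof of Theorem
\ref{thm:main} with $\theta=1$, adding to the definition of $\cB_0$ that $\Disc(E)$
is squarefree with at most $k_0$ prime factors. Theorem \ref{thm:hit}(ii) and
\eqref{eq:exc} give $|\cB_0|\gg X^{5/6}/(\log X)^4$. The statement on Selmer groups
follows as in Corollary \ref{cor:selmer}.
\end{proof}

\end{document}
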